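# Maximal zero-free functions are not cyclic: the Shields–Nikolski problem and invertibility in the bidisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borichev, Hedenmalm and Volberg obtained non-cyclic vectors in large Bergman spaces as infinite products of exponentials that are as large as the norm allows. We settle two other problems, using this idea for the second. First, every Banach space of holomorphic functions on the disc that contains the polynomials and is invariant under multiplication by $z$ contains a zero-free non-cyclic function. This answers a 1974 question of Shields and Nikolski. Second, there is a non-cyclic $f\in H^2(\mathbb D^2)$ such that $1/f\in H^q(\mathbb D^2)$ for every $q<\infty$. Consequently, invertibility does not imply completeness in the Wintner–Beurling dilation problem.

## 1. Problems and results

A *Banach space of holomorphic functions* on a domain $\Omega\subset\mathbb C^d$ is always assumed to have continuous point evaluations $\mathrm{ev}_\lambda$. A function is *cyclic* if its polynomial multiples are dense. All closures in Banach spaces are norm closures. We make no claim about weak-star cyclicity.

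### 1.1. Can zeros be the only obstruction to cyclicity?

**Problem 1.** Is there a Banach space $X$ of holomorphic functions on $\mathbb D$, containing the polynomials and satisfying $zX\subset X$, in which a function is cyclic if and only if it has no zeros in $\mathbb D$?

The problem goes back to Shields [S] and Nikolski [N1]. It is the first open problem listed in Nikolski's December 2026 survey [N3, §1.9].

Nikolski [N1], continuing work of Beurling, showed that certain inductive limits of Banach spaces do have this property. In Banach spaces, zero-free non-cyclic functions have been constructed one class at a time. For large weighted Bergman spaces, this was done:

- by Nikolski, for special weights;
- by Atzmon, for radial weights satisfying regularity conditions;
- by Borichev, Hedenmalm and Volberg, for radial weights of at least doubly exponential decay.

See [BHV, §2.1] for these results. Esterle [Es] studies the related question of whether non-trivial invariant subspaces with the division property always exist.

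We answer Problem 1 in the negative, with no assumption of regularity, symmetry or reflexivity. A *multiplier* of $X$ is a holomorphic function $a$ with $aX\subset X$.

**Theorem A.** *Let $X$ be a Banach space of holomorphic functions on a domain $\Omega\subset\mathbb C^d$. Let $\mathcal A$ be any unital algebra of multipliers of $X$, and put $[f]=\overline{\mathcal Af}$.*

*(a) If $\dim X\ge2$ and $X$ contains a zero-free function, then $X$ contains a zero-free function $f$ with $[f]\ne X$.*

*(b) Under the same hypotheses, the distance from any zero-free $f_0\in X$ to the set of such functions $f$ is at most*
$$\inf_{\lambda\in\Omega}\frac{|f_0(\lambda)|}{\|\mathrm{ev}_\lambda\|}.$$

*(c) If $\mathcal A$ contains a non-constant function, then for every $f_0\in X\setminus\{0\}$ there is a zero-free holomorphic function $v$ on $\Omega$ such that $vf_0\in X$ and $[vf_0]\subsetneq[f_0]$.*

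Problem 1 is the case $\Omega=\mathbb D$, $\mathcal A=\mathbb C[z]$ of (a). We also obtain a positive answer to the question in the title of [Es].

**Corollary 1.** *Let $X\neq\{0\}$ be a Banach space of holomorphic functions on $\mathbb D$. Suppose that multiplication by $z$ and the backward shift $Rg=(g-g(0))/z$ are bounded on $X$, and that $R$ has spectral radius at most $1$. Then there is a closed $z$-invariant subspace $M$, with $\{0\}\ne M\ne X$, that has the division property: if $g\in M$, $\lambda\in\mathbb D$ and $g(\lambda)=0$, then $g/(z-\lambda)\in M$.*

### 1.2. Does invertibility imply cyclicity in the polydisc?

**Problem 2.** If $f$ and $1/f$ belong to $H^2(\mathbb D^d)$, where $2\le d\le\infty$, must $f$ be cyclic?

For $d=\infty$ we mean the space of power series in infinitely many variables with square-summable coefficients.

This is the polydisc case of [BS, Question 4]. The answer is yes for $H^2(\mathbb D)$, and no for the Bergman space, by Borichev and Hedenmalm [BH]. In the polydisc, the best known results are as follows.

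- Hedenmalm, Lindqvist and Seip [HLS, Theorem 5.7] proved cyclicity when, in addition, $f$ or $1/f$ is bounded.
- Nikolski [N2] proved cyclicity when $f\in H^{2+\varepsilon}$ and $1/f\in H^\varepsilon$ for some $\varepsilon>0$.
- Dan and Guo [DG, §6] extended these results. They record Problem 2 as open even for two variables.
- Non-cyclic functions in $H^2(\mathbb D^2)$ can be outer (Rudin [R]), and can decrease arbitrarily slowly (Massaneda and Thomas [MT]).

**Theorem B.** *There is a holomorphic function $W$ on $\mathbb D^2$ such that $F=e^W$ has the following properties.*

*(a) $F\in H^1(\mathbb D^2)$, and $1/F\in H^q(\mathbb D^2)$ for every $0<q<\infty$.*

*(b) For every $0<p<\infty$, the function $F^{1/p}=e^{W/p}$ is not cyclic in $H^p(\mathbb D^2)$.*

Together with the results above, this determines the exact range of exponents.

**Corollary 2.** *(a) Let $2\le d\le\infty$, $2\le a\le\infty$ and $0<b\le\infty$. The conditions $f\in H^a$, $1/f\in H^b$ imply that $f$ is cyclic in $H^2(\mathbb D^d)$ if and only if $a>2$ or $b=\infty$.*

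*(b) There is a function $\varphi(x)=\sum c_n\sqrt2\sin(\pi nx)$, with $c_1=1$ and with $c_n=0$ unless $n=2^j3^k$, such that the Dirichlet series $\sum c_nn^{-s}$ and its reciprocal both have square-summable coefficients, but $\{\varphi(nx)\}_{n\ge1}$ is not complete in $L^2(0,1)$.*

### 1.3. The method and its sources

The idea of [BHV], which develops that of [BH], is that *maximal largeness prevents cyclicity*. One multiplies exponentials, making each partial product as large as the norm permits on a well-distributed set. For the limit $F$, a bound on $\|QF\|$ then restricts $Q$ so severely that $Q$ cannot approximate $1/F$.

The proof of Theorem B follows this scheme on the diagonal of the bidisc. Detecting non-cyclicity on the diagonal is a known device [R, MT]. The difficulty is to control both $F$ and $1/F$ on the torus. We do this by applying the classical divided-difference extension to the *logarithm*. This extension is an average over chords, so it preserves upper and lower bounds for real parts. An $L^2$ recursion replaces the Lagrange interpolation of [BHV].

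For Theorem A we multiply exponentials until no further progress is possible, and we measure maximality in the Bishop–Phelps order that underlies Ekeland's variational principle [Ek]. Variational arguments for invariant subspaces have been used by Lomonosov, by Ansari and Enflo, and by Atzmon and Godefroy. Multiplicative variations are familiar from extremal problems for non-vanishing functions; see, for example, [ABKS].

## 2. Proof of Theorem A

### 2.1. A maximal product of exponentials

**Lemma 1.** *Let $\mathcal L$ be a linear space of mutually commuting bounded operators on a Banach space $X$. Let $x_0\in X$ and $\mathcal O=\{e^Tx_0:T\in\mathcal L\}$. Suppose that $y\notin\overline{\mathcal O}$ and $0<\kappa<1$. Then there is $x\in\overline{\mathcal O}$ such that*
$$\|x-x_0\|\le\frac{\|y-x_0\|}{\kappa},\qquad \operatorname{dist}(y-x,\mathcal Lx)\ge\frac{1-\kappa}{1+\kappa}\,\|y-x\|>0 .$$

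*Proof.* The first half is the standard proof of Ekeland's principle. Write $u\preceq v$ if
$$\kappa\|u-v\|\le\|y-u\|-\|y-v\|.$$
This relation is reflexive, transitive and closed. Given $x_n\in\mathcal O$, put
$$d_n=\inf\{\|y-v\|:v\in\mathcal O,\ x_n\preceq v\}.$$
Choose $x_{n+1}\in\mathcal O$ with $x_n\preceq x_{n+1}$ and $\|y-x_{n+1}\|\le d_n+2^{-n}$. Thus $x_{n+1}=e^{T_n}x_n$ for some $T_n\in\mathcal L$.

Telescoping gives $\kappa\sum\|x_{n+1}-x_n\|\le\|y-x_0\|$. Hence $x_n$ converges to some $x\in\overline{\mathcal O}$ satisfying the first assertion, and $x_n\preceq x$ for all $n$.

We claim that
$$\|y-x\|\le\|y-v\|+\kappa\|v-x\|\qquad(v\in\overline{\mathcal O}).\tag{1}$$
By continuity it suffices to consider $v\in\mathcal O$. If (1) fails for such a $v$, then $x\preceq v$ and $\|y-v\|<\|y-x\|$. But then $x_n\preceq v$ for every $n$, so
$$\|y-v\|\ge d_n\ge\|y-x_{n+1}\|-2^{-n}\longrightarrow\|y-x\|.$$
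This is a contradiction, and (1) follows.

Now fix $T\in\mathcal L$. Put $b=y-x\neq0$ and $\delta=\|Tx-b\|$. By commutativity, $e^{tT}x\in\overline{\mathcal O}$. Substitute $v=e^{tT}x=x+tTx+O(t^2)$ in (1), with $0<t<1$:
$$\begin{aligned}\|b\|&\le\|b-tTx\|+\kappa t\|Tx\|+O(t^2)\\&\le(1-t)\|b\|+t\delta+\kappa t(\|b\|+\delta)+O(t^2).\end{aligned}$$
Subtract $\|b\|$, divide by $t$, and let $t\to0$. This gives $(1-\kappa)\|b\|\le(1+\kappa)\delta$. ∎

### 2.2. Application to holomorphic functions

By the closed graph theorem, each $a\in\mathcal A$ acts as a bounded operator on $X$. The exponential of this operator is multiplication by $e^a$.

By the uniform boundedness principle, convergence in $X$ implies locally uniform convergence. By Hurwitz's theorem, the set
$$Z=\{f\in X: f\text{ has no zeros in }\Omega\}\cup\{0\}$$
is therefore closed. It is invariant under multiplication by $e^a$ for each $a\in\mathcal A$. Lemma 1, with $x_0=f_0$ and $y=g$, yields the following statement.

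> $(*)$ Suppose that $f_0$ is zero-free, $g\in X\setminus Z$, $0<\kappa<1$, and $\|g-f_0\|<\kappa\|f_0\|$. Then there is a zero-free $f\in X$ with $[f]\ne X$ and $\|f-f_0\|\le\|g-f_0\|/\kappa$.

Indeed, the lemma gives $f\in Z$ with $g-f\notin[f]$. Also $f\neq0$, because $\|f-f_0\|<\|f_0\|$.

*Proof of (a).* Let $f_1\in X$ be zero-free. Since $\dim X\ge2$, some non-zero $g_1\in X$ has a zero. The two functions are linearly independent, so the segment from $f_1$ to $g_1$ avoids $0$. Let $f_0$ be the last point of this segment in the closed set $Z$. Then $f_0$ is zero-free and $f_0\ne g_1$. Apply $(*)$ with $\kappa=1/2$, taking for $g$ a later point of the segment sufficiently close to $f_0$.

*Proof of (b).* Let $\rho$ be the infimum in the statement, so that $\rho\le\|f_0\|$. If $\rho=\|f_0\|$, use small non-zero multiples of the function from (a).

Otherwise, take $\rho<\rho'<\|f_0\|$. There are $\lambda\in\Omega$ and $u\in X$ with $u(\lambda)=f_0(\lambda)$ and $\|u\|<\rho'$. Then $g=f_0-u$ is non-zero and vanishes at $\lambda$, so $g\notin Z$. Apply $(*)$, and let $\kappa\uparrow1$ and $\rho'\downarrow\rho$.

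*Proof of (c).* Given $\lambda\in\Omega$, choose a small closed one-dimensional disc in $\Omega$, centred at $\lambda$, on whose boundary circle $f_0$ does not vanish. Then $|f_0|$ is bounded below on all sufficiently small translates of this circle. The maximum principle gives $|a|\le C\|af_0\|$ in a neighbourhood of $\lambda$, where $C$ and the neighbourhood do not depend on $a\in\mathcal A$.

It follows that every element of $[f_0]$ has the form $vf_0$, where $v$ is holomorphic and satisfies the same estimates. Hence
$$X'=\{v:vf_0\in[f_0]\},\qquad\|v\|_{X'}=\|vf_0\|,$$
is a Banach space of holomorphic functions. It contains $\mathcal A$, and the elements of $\mathcal A$ are multipliers of $X'$. In particular, $1\in X'$ and $\dim X'\ge2$. Apply (a) to $X'$. ∎

*Proof of Corollary 1.* Applying a power of $R$ to a non-zero function gives $g\in X$ with $g(0)\ne0$. Since $g-zRg=g(0)$, the space contains the constants, and hence the polynomials. By Theorem A(a), with $\mathcal A=\mathbb C[z]$, there is a zero-free $f$ such that $M=[f]\ne X$.

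For $\lambda\in\mathbb D$ put $R_\lambda=R(I-\lambda R)^{-1}$. Since $(z-\lambda)v=(I-\lambda R)(zv)$, we have $R_\lambda((z-\lambda)v)=v$ for all $v\in X$.

Suppose that $g\in M$ and $g(\lambda)=0$. Choose polynomials $p_k$ with $p_kf\to g$. Since $f(\lambda)\ne0$, we have $p_k(\lambda)\to0$. Write $p_k-p_k(\lambda)=(z-\lambda)q_k$. Then $(z-\lambda)q_kf\to g$, so $q_kf\to R_\lambda g$. Thus $R_\lambda g\in M$ and $(z-\lambda)R_\lambda g=g$. ∎

## 3. Proof of Theorem B

Let $m$ be normalized Lebesgue measure on $\mathbb T$, let $m_2=m\times m$, and let $P_r$ be the Poisson kernel. For $G$ holomorphic on $\mathbb D^2$, put
$$\|G\|_{H^p}^p=\sup_{r<1}\int_{\mathbb T^2}|G(r\xi)|^p\,dm_2(\xi).$$

### 3.1. Parameters and profiles

For $n\ge1$ put
$$A_n=10^n,\quad \eta_n=\frac1{4\sqrt n},\quad N_n=\lceil A_n^5e^{A_n}\rceil,\quad t_n=\frac1{10A_n^5N_n},\quad r_n=1-t_n .$$
Then
$$A_n^2N_n\le\frac1{t_n}\le20A_n^{10}e^{A_n}\le e^{A_{n+1}}\le10^{-5}N_{n+1}.\tag{2}$$
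In particular, $t_{n+1}\le t_n/2$. Also put $A_0=1$, $B_0=0$ and $B_n=\sum_{j=1}^n8\eta_jA_j$. Since $8\eta_j\le2$ and $\eta_j\to0$,
$$B_{n-1}\le A_n,\qquad B_n/A_n\to0.\tag{3}$$

Let $I_n\subset\mathbb T$ be the arc centred at $1$ of measure $\eta_n$. Let $\psi_n$ equal $1$ on the concentric arc of measure $2\eta_n$, and $-2\eta_n/(1-2\eta_n)$ elsewhere. Then $\psi_n$ has mean zero, and $-1\le-4\eta_n\le\psi_n\le1$.

Put $D=A_n^2$ and $\phi_n=\psi_n*K_D$, where $K_D$ is the Fejér kernel of degree $D-1$. Recall that $K_D(e^{2\pi ix})\le1/(4Dx^2)$ for $0<|x|\le1/2$. On $I_n$ this gives
$$1-\phi_n\le2\int_{|x|\ge\eta_n/2}\frac{dx}{4Dx^2}=\frac{2}{D\eta_n}\le\frac1{A_n}.$$
Thus
$$-4\eta_n\le\phi_n\le1\ \text{ on }\mathbb T,\qquad\phi_n\ge1-1/A_n\ \text{ on }I_n.\tag{4}$$
The polynomial $h_n(z)=2\sum_{k=1}^{D-1}\widehat\phi_n(k)z^k$ satisfies $\operatorname{Re}h_n=\phi_n$ and $|h_n|\le2A_n^2$ on $\mathbb T$.

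Finally, let
$$E_n=\{\zeta\in\mathbb T:\zeta^{N_n}\in I_n\}.$$
Note that $m(E_n)=\eta_n$.

### 3.2. The logarithm on the diagonal

**Lemma 2.** *There are polynomials $w_1,w_2,\dots$ such that, with $S_0=0$ and $S_n=w_1+\dots+w_n$:*

*(i) $\deg w_n\le A_n^2N_n$, and $|w_n(z)|\le4A_n^3|z|^{N_n/2}$ on $\overline{\mathbb D}$;*

*(ii) $-B_n\le\operatorname{Re}S_n\le A_n$ on $\overline{\mathbb D}$;*

*(iii) $\operatorname{Re}S_n\ge A_n-2$ on $E_n$.*

*Proof.* Suppose that $S_{n-1}$ has been constructed. On $\mathbb T$ put $a_n=A_n-\operatorname{Re}S_{n-1}$. By (2), (3) and the induction hypothesis, $a_n$ is a real trigonometric polynomial of degree at most $N_n/2$, and $0\le a_n\le2A_n$. Define
$$w_n(\zeta)=a_n(\zeta)\,h_n(\zeta^{N_n}),\qquad\zeta\in\mathbb T .$$
Its Fourier spectrum lies in $[N_n/2,\,A_n^2N_n]$, so it is an analytic polynomial. Its modulus on $\mathbb T$ is at most $4A_n^3$. The Schwarz lemma gives (i).

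Since $a_n$ is real, on $\mathbb T$ we have
$$\operatorname{Re}S_n=\operatorname{Re}S_{n-1}+a_n\phi_n(\zeta^{N_n})=A_n-a_n\bigl(1-\phi_n(\zeta^{N_n})\bigr).$$
By (4), the middle expression is at least $-B_{n-1}-8\eta_nA_n=-B_n$. The last expression is at most $A_n$, and it is at least $A_n-2$ on $E_n$. The maximum principle extends (ii) to the disc. ∎

By (i), the series $S=\sum w_n$ converges locally uniformly in $\mathbb D$, and $S(0)=0$. Let $V_n$ be the primitive of $w_n$ with $V_n(0)=0$. Integrating (i) along radii gives
$$\max_{\overline{\mathbb D}}|V_n|\le8A_n^3/N_n\le8A_n^{-2}e^{-A_n}.\tag{5}$$

The largeness property we need is
$$\operatorname{Re}S(r_n\zeta)\ge A_n-3\qquad(\zeta\in E_n).\tag{6}$$
To prove it, note that $|S_n|\le5A_n^3$ on $\overline{\mathbb D}$ and $\deg S_n\le A_n^2N_n$. Bernstein's inequality gives $|S_n'|\le5A_n^5N_n=1/(2t_n)$. Hence
$$|S_n(r_n\zeta)-S_n(\zeta)|\le1/2.$$
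For $j>n$, Cauchy's estimate, (5) and (2) give
$$|w_j(r_n\zeta)|\le8A_j^{-2}e^{-A_j}/t_n\le8A_j^{-2}.$$
The sum of these bounds over $j>n$ is less than $1/2$. Now (6) follows from (iii).

### 3.3. Extension to the bidisc: proof of (a)

For $w$ holomorphic in $\mathbb D$, define the chord average
$$(\mathcal Cw)(z_1,z_2)=\int_0^1w\bigl((1-\tau)z_1+\tau z_2\bigr)\,d\tau .$$
Put
$$W=\mathcal CS,\qquad F=e^W.$$
The polynomials $\mathcal CS_k$ converge to $W$ locally uniformly in $\mathbb D^2$, and $W(z,z)=S(z)$.

Since $\mathcal C$ is an average, Lemma 2(ii) gives
$$-B_k\le\operatorname{Re}\mathcal CS_k\le A_k\quad\text{on }\overline{\mathbb D}^2\qquad(k\ge0).\tag{7}$$
Put $\delta_j=A_j^{-1}e^{-A_j}$. For distinct $z_1,z_2\in\overline{\mathbb D}$, estimate (5) gives
$$|\mathcal Cw_j(z_1,z_2)|=\left|\frac{V_j(z_2)-V_j(z_1)}{z_2-z_1}\right|\le\frac{16}{A_j}\cdot\frac{\delta_j}{|z_1-z_2|}.\tag{8}$$

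Up to a null set, $\mathbb T^2$ is the disjoint union of the sets
$$U_0=\{|\xi_1-\xi_2|\ge\delta_1\},\qquad U_n=\{\delta_{n+1}\le|\xi_1-\xi_2|<\delta_n\}\quad(n\ge1).$$
For $n\ge1$ we have $m_2(U_n)\le\delta_n$. By (8), on $U_n$ we have $\sum_{j>n}|\mathcal Cw_j|\le16/9<2$. Using (7) at the index $\min(k,n)$, we obtain
$$-B_n-2\le\operatorname{Re}\mathcal CS_k\le A_n+2\quad\text{on }U_n,\qquad\text{for all }k,n\ge0.$$
Therefore, for every $k$ and every $0<q<\infty$,
$$\int_{\mathbb T^2}|e^{\mathcal CS_k}|\,dm_2\le e^3+e^2\sum_{n\ge1}\frac1{A_n},$$
$$\int_{\mathbb T^2}|e^{-\mathcal CS_k}|^q\,dm_2\le e^{2q}\Bigl(1+\sum_{n\ge1}e^{qB_n-A_n}\Bigr).$$
The last series converges by (3).

The functions $e^{\pm\mathcal CS_k}$ are entire, so by subharmonicity their means over $r\mathbb T^2$, $r<1$, obey the same bounds. Letting $k\to\infty$ with $r$ fixed proves (a).

### 3.4. Largeness restricts the multipliers

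We use the standard diagonal estimate
$$\int_{\mathbb T}|G(r\zeta,r\zeta)|^p\,dm(\zeta)\le\frac2{1-r}\,\|G\|_{H^p}^p\qquad(0<r<1).\tag{9}$$
To check it, we may assume by dilation that $G$ is holomorphic near $\overline{\mathbb D}^2$. Subharmonicity in each variable gives
$$|G(r\zeta,r\zeta)|^p\le\int_{\mathbb T^2}P_r(\zeta\bar\xi_1)P_r(\zeta\bar\xi_2)\,|G(\xi)|^p\,dm_2(\xi).$$
Integrate in $\zeta$ and use $P_r*P_r=P_{r^2}\le2/(1-r)$.

**Lemma 3.** *For every $L>0$ there is a constant $C_L$ with the following property. If $0<p<\infty$ and $Q$ is a polynomial with $\|QF^{1/p}\|_{H^p}^p\le L$, then*
$$\int_{\mathbb T}\log^+|Q(r_n\zeta,r_n\zeta)|^p\,dm(\zeta)\le C_L\Bigl(\frac{16}{15}\Bigr)^n\qquad(n\ge1).$$

*Proof.* The function $u(z)=\log^+|Q(z,z)|^p$ is continuous, non-negative, subharmonic and bounded in $\mathbb D$. Put $u_n(\zeta)=u(r_n\zeta)$ and $\mu_n=\|u_n\|_{L^2(m)}$.

*Step 1: an estimate on $E_n$.* Apply (9) to $QF^{1/p}$, and use (6) and (2):
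$$\int_{E_n}e^{u_n}\,dm\le1+e^{3-A_n}\frac{2L}{t_n}\le1+40e^3LA_n^{10}=:e^{b_n}.$$
We have $u_n\le b_n+(u_n-b_n)^+$, and $(x^+)^2\le2e^x$ for all real $x$. Hence
$$\|1_{E_n}u_n\|_{L^2(m)}\le b_n+\sqrt2\le Cn,\tag{10}$$
where $C$ depends only on $L$.

*Step 2: passing to the previous circle.* Let $n\ge2$ and $\rho=r_{n-1}/r_n$. Then
$$\rho\le1-(t_{n-1}-t_n)\le1-t_{n-1}/2.$$
By (2), $N_nt_{n-1}\ge10^5$, so $\sigma:=\rho^{N_n}\le1/3$. Comparing Fourier series, we find
$$(P_\rho*1_{E_n})(\zeta)=(P_\sigma*1_{I_n})(\zeta^{N_n})\ge\frac{1-\sigma}{1+\sigma}\,\eta_n\ge\frac{\eta_n}2 .$$
The Cauchy–Schwarz inequality now gives the pointwise bound
$$\bigl(P_\rho*(1_{\mathbb T\setminus E_n}u_n)\bigr)^2\le\Bigl(1-\frac{\eta_n}2\Bigr)\,P_\rho*(u_n^2).$$
By subharmonicity,
$$0\le u_{n-1}\le P_\rho*(1_{\mathbb T\setminus E_n}u_n)+P_\rho*(1_{E_n}u_n).$$
Take $L^2$ norms, and use (10) and $\sqrt{1-x}\le1-x/2$. This yields
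$$\mu_{n-1}\le\Bigl(1-\frac{\eta_n}4\Bigr)\mu_n+Cn.\tag{11}$$

*Step 3: descent from the boundary.* Put $\gamma_n=\prod_{j=1}^n(1-\eta_j/4)$. Since $\eta_j/4=1/(16\sqrt j)$,
$$(15/16)^n\le\gamma_n\le e^{-\sqrt n/16}.$$
Multiplying (11) by $\gamma_{n-1}$ gives
$$\gamma_{n-1}\mu_{n-1}\le\gamma_n\mu_n+Cn\gamma_{n-1}.$$
Since $u$ is bounded, $\gamma_k\mu_k\to0$ as $k\to\infty$. Summing, we obtain
$$\gamma_n\mu_n\le C\sum_{j\ge2}j\gamma_{j-1}=:C_L<\infty .$$
This constant does not depend on $Q$. Finally, $\int u_n\,dm\le\mu_n\le C_L(16/15)^n$. ∎

### 3.5. Proof of (b)

Suppose that $Q_kF^{1/p}\to1$ in $H^p(\mathbb D^2)$ for some polynomials $Q_k$. Then $L=\sup_k\|Q_kF^{1/p}\|_{H^p}^p$ is finite. Also $Q_k(z,z)\to e^{-S(z)/p}$ locally uniformly in $\mathbb D$. Letting $k\to\infty$ in Lemma 3 gives
$$\int_{\mathbb T}\bigl(\operatorname{Re}S(r_n\zeta)\bigr)^-\,dm(\zeta)\le C_L\Bigl(\frac{16}{15}\Bigr)^n\qquad(n\ge1).$$
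On the other hand, $\operatorname{Re}S$ has mean zero on each circle, because $S(0)=0$. By (6),
$$\int_{\mathbb T}\bigl(\operatorname{Re}S(r_n\zeta)\bigr)^-dm=\int_{\mathbb T}\bigl(\operatorname{Re}S(r_n\zeta)\bigr)^+dm\ge\eta_n(A_n-3)=\frac{10^n-3}{4\sqrt n}.$$
These two estimates are incompatible for large $n$. This proves Theorem B. ∎

### 3.6. Proof of Corollary 2

Let $f=F^{1/2}$. Then $f(0)=1$, $f\in H^2(\mathbb D^2)$, and $1/f\in H^b(\mathbb D^2)$ for all $b<\infty$.

Regard $f$ as a function of $d$ variables. Setting all variables after the second equal to zero is a contraction from $H^2(\mathbb D^d)$ onto $H^2(\mathbb D^2)$. It fixes $1$ and maps polynomial multiples of $f$ to polynomial multiples of $f$. Hence $f$ is not cyclic in $H^2(\mathbb D^d)$. This proves the "only if" part of (a). The "if" part is given by the results of [N2] and [HLS] quoted in §1.2.

For (b), write $n=\prod p_j^{\alpha_j(n)}$, where $p_1=2,p_2=3,\dots$ are the primes. The Bohr transform $\sqrt2\sin(\pi nx)\mapsto z^{\alpha(n)}$ is a unitary map from $L^2(0,1)$ onto $H^2(\mathbb D^\infty)$. It turns dilation by $n$, acting on odd $2$-periodic functions, into multiplication by $z^{\alpha(n)}$.

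Let $\varphi$ be the preimage of $f$. Its dilations are incomplete because $f$ is not cyclic. Its Dirichlet series is $f(2^{-s},3^{-s})$, with reciprocal $(1/f)(2^{-s},3^{-s})$. Both have square-summable coefficients. ∎
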